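\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{indentfirst}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\step}[1]{\medskip\par{\bf #1:}}

\title{The tree packing conjecture when no tree\\ has almost $n$ leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Gy\'arf\'as conjectured that $K_n$ can be decomposed into any given trees of orders $2,3,\dots,n$.
For every $\eps>0$ and all large $n$, we prove the conjecture whenever no tree has more than $(1-\eps)n$ leaves.
There is no condition on the degrees, and the trees of order at most $(1-\eps)n$ are completely arbitrary.
In particular, the smallest $(1-o(1))n$ trees always pack into $K_n$, which is the approximate form of the conjecture.
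The main new tool is an explicit fractional packing of arbitrary trees that interpolates between packings of stars and packings of paths.
\end{abstract}

\section{Introduction}

Graphs $G_1,\dots,G_t$ \emph{pack} into a graph $G$ if $G$ contains pairwise edge-disjoint copies of them. Our subject is the tree packing conjecture (TPC) of Gy\'arf\'as from 1976 (see \cite{GL}).

\begin{conj}\label{tpc}
If $T_1,T_2,\dots,T_{n-1}$ are trees with $|T_i|=n-i+1$, then they pack into $K_n$.
\end{conj}

The trees have $\binom n2$ edges in total, so such a packing uses every edge of $K_n$.

Gy\'arf\'as and Lehel \cite{GL} settled the case where at most two trees are not stars, and the case where every tree is a star or a path (see also Zaks and Liu \cite{ZL}). For arbitrary trees, progress has been made from both ends of the sequence. Bollob\'as \cite{Bo} packed the smallest $n/\sqrt2$ trees. He observed that the Erd\H os--S\'os conjecture, which has recently been proved (see \cite{RS}), raises this to $\sqrt3n/2$. The three largest trees were packed by Hobbs, Bourgeois and Kasiraj \cite{HBK}, and the five largest, for large $n$, by \.Zak \cite{Za}. Balogh and Palmer \cite{BP} packed the largest $n^{1/4}/10$ trees into $K_{n+1}$, and into $K_n$ when none is a star. Janzer and Montgomery \cite{JM} packed the largest $cn$ trees for a small constant $c>0$. They also pointed to the problem of packing the smallest $(1-o(1))n$ trees with no degree bound.

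Results that reach all or almost all of the edges of $K_n$ for a general class of trees have assumed a degree bound on every tree. Approximate versions of the TPC were proved by B\"ottcher, Hladk\'y, Piguet and Taraz \cite{BHPT} for bounded degree, and by Ferber and Samotij \cite{FS} for degree at most $cn/\log n$. The exact statement for large $n$ was proved by Joos, Kim, K\"uhn and Osthus \cite{JKKO} for bounded degree (allowing $o(n)$ exceptional smallest trees), and by Allen, B\"ottcher, Clemens, Hladk\'y, Piguet and Taraz \cite{ABCHPT} for degree at most $cn/\log n$. An algebraic proof of the whole conjecture is claimed in the preprint \cite{CCG}. We are not aware that it has been confirmed, and we do not use it.

Leaves are \emph{independent} if their neighbors are distinct. A path in a tree is \emph{bare} if all of its vertices have degree $2$ in the tree. The \emph{length} of a path is its number of edges. An edge of $K_n$ is \emph{colored} once some tree uses it. We write $a\gg b$ if $b$ is sufficiently small in terms of $a$. In expressions such as $O(1)$ or $O(n^{0.1})$ the implied constant may depend on all fixed parameters, while in $O(\gamma)$ or $O(\eta)$ it is absolute. We omit rounding where it does not matter. Our main result is the following.

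\begin{thm}\label{main}
Let $\eps>0$ and let $n$ be sufficiently large. If $T_1,T_2,\dots,T_{n-1}$ are trees with $|T_i|=n-i+1$, and none of them has more than $(1-\eps)n$ leaves, then they pack into $K_n$.
\end{thm}

The hypothesis concerns only the $\eps n$ largest trees, and even these may have vertices of degree $(1-\eps)n$. The other trees may be stars, paths or anything else, in any order. Taking the largest trees to be paths gives the approximate TPC for all trees.

\begin{cor}\label{approx}
Let $\eps>0$ and let $n$ be sufficiently large. Any trees of orders $2,3,\dots,\lfloor(1-\eps)n\rfloor$ pack into $K_n$.
\end{cor}

Theorem~\ref{main} does not settle Conjecture~\ref{tpc}. It leaves open the sequences containing a tree with $n-o(n)$ leaves, and for this reason it does not contain the theorems of \cite{ABCHPT} or \cite{JM}. Note that the unrestricted conjecture for large $n$ is equivalent to the conjecture for every $n$: if all trees of order greater than $m$ are stars, then the others must decompose a $K_m$.

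Section~\ref{prelim} collects the tools we need, and Section~\ref{proof} contains the proof of Theorem~\ref{main}.

\section{Preliminaries}\label{prelim}

We use the following form of the nibble, due to Ehard, Glock and Joos \cite{EGJ}.

\begin{thm}\label{egj}
Let $0<\delta<1$, $r\ge2$ and $\zeta=\delta/(50r^2)$, and let $\Delta$ be sufficiently large. Let $\mathcal H$ be an $r$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$ and at most $\exp(\Delta^{\zeta^2})$ edges. Suppose we are given at most $\exp(\Delta^{\zeta^2})$ functions $f:E(\mathcal H)\to\mathbb R_{\ge0}$, each with $\sum_e f(e)\ge\Delta^{1+\delta}\max f$. Then some matching $\mathcal M$ satisfies $\sum_{e\in\mathcal M}f(e)=(1\pm\Delta^{-\zeta})\sum_ef(e)/\Delta$ for all of them.
\end{thm}

\begin{cor}\label{nibble}
Fix $C$. Consider a multihypergraph with at most $n^C$ edges, each nonempty and of size at most $C$, and with edge weights $w(e)\ge0$. Suppose that all weighted degrees are at most $1$ and all weighted codegrees are at most $n^{-1/200}$. Suppose we are given at most $n^C$ functions $f$ from the edges to $[0,C]$, each with $\sum_e w(e)f(e)\ge\sqrt n$. Then some matching $\mathcal M$ satisfies $\sum_{e\in\mathcal M}f(e)=(1+o(1))\sum_ew(e)f(e)$ for all of them.
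\end{cor}

\begin{proof}
Put $\Delta=n^{C+1}$. Replace each $e$ by $\lfloor\Delta w(e)\rfloor$ copies, and pad each copy to size $C+1$ with new vertices. Apply Theorem~\ref{egj} with $\Delta^\delta=n^{1/200}$.
\end{proof}

Most of our concentration estimates come from McDiarmid's inequality \cite{McD}, in the following form. Let $\Sigma$ be a sum of nonnegative terms, each depending on at most $C$ of a family of independent experiments. Suppose that the maximum values of all terms sum to at most $A$, and that those of the terms depending on any one experiment sum to at most $B$. Then
\begin{equation}\label{mcd}
\Pr(|\Sigma-\mathbb E\Sigma|\ge t)\le2\exp\left(-2t^2/(CAB)\right).
\end{equation}
We also use Chernoff's bound, including the version in which a sequence of indicators has conditional expectations summing to at most $m$. Their sum then exceeds $2m$ with probability at most $e^{-m/3}$.

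The next theorem is due to Hakimi \cite{Ha}.

\begin{thm}\label{hakimi}
Let $G$ be a graph and let $d^+(v)$, $v\in V(G)$, be nonnegative integers with sum $e(G)$. If $e(G[X])\le\sum_{v\in X}d^+(v)$ for every $X\subset V(G)$, then $G$ has an orientation with outdegrees $d^+(v)$.
\end{thm}

We need three more claims. The first is a variant of a well-known dichotomy (see \cite{Kr,BP}).

\begin{claim}\label{bare}
A tree with at least $m$ non-leaves has $s$ independent leaves or at least $m/(L+1)-4s$ disjoint bare paths of length $L$.
\end{claim}

\begin{proof}
Suppose that fewer than $s$ vertices are adjacent to leaves. The subtree formed by the non-leaves then has fewer than $s$ leaves, and so fewer than $s$ vertices of degree at least $3$. Delete from it these vertices and all neighbors of leaves. What remains is a union of at most $2s$ bare paths with at least $m-2s$ vertices in total. Cut them into paths of length $L$.
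\end{proof}

\begin{claim}\label{cut}
Fix $K$ and let $n$ be large. Let $T$ be a tree with $n/K\le|T|\le n$ and at most two marked vertices. Then there are sets $H\subset S\subset V(T)$, with the marked vertices in $S$, $|H|\le4n^{0.01}$ and $|S|\le10|T|/K$, such that:
\begin{enumerate}\itemsep0em
\item[(1)] every vertex outside $H$ has degree at most $n^{0.99}$ and at most two neighbors in $H$;
\item[(2)] every component of $T-S$ has at most $K$ vertices, and has either one neighbor in $S$, or two whose distance is even and at least $4$;
\item[(3)] every vertex of $H$ is adjacent to no component of $T-S$ or to at least $n^{0.98}$ of them.
\end{enumerate}
\end{claim}

\begin{proof}
To \emph{close} a set, add the vertices of degree at least $3$ in the smallest subtree containing it. This at most doubles the set, and afterwards every component of its complement has at most two neighbors in it. Let $H$ be the closure of the set of vertices of degree greater than $n^{0.99}$.

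Root $T$ and repeatedly cut off a smallest rooted subtree with more than $K$ vertices. This gives at most $|T|/K$ vertices whose removal leaves components of order at most $K$. Add $H$ and the marked vertices to these, and let $S$ be the closure. Fewer than $|S|$ components have two neighbors in $S$. For each of them, if the two neighbors are at odd distance, add to $S$ the first inner vertex of the path between them. If the distance is now $2$, add the middle vertex. This gives (2).

Finally, as long as some vertex of $H$ violates (3), add to $S$ all components adjacent to it. This adds $O(n^{0.99})$ vertices.
\end{proof}

\begin{claim}\label{match}
Let $G$ be a bipartite graph with classes $A,B$, where $|A|=d\le|B|$, and with minimum degree at least $s$. Suppose that any $s$ vertices of $A$ and any $s$ vertices of $B$ span at least $e>0$ edges. Then $G$ has a matching covering $A$. If $|B|=d$ and $e\ge6d$, then a uniformly random perfect matching contains any given edge with probability at most $2d/e$.
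\end{claim}

\begin{proof}
Hall's condition is clear for $X\subset A$ with $|X|\le s$. If $s<|X|\le d-s$, then $X$ has more than $|B|-s$ neighbors. If $|X|>d-s$, then every vertex of $B$ is a neighbor of $X$.

Now take a perfect matching containing $ab$. There are at least $e$ edges $a'b'$ with $a'$ matched to a neighbor of $a$ and $b'$ matched to a neighbor of $b$. At least $e-3d\ge e/2$ of them avoid $a$, $b$ and the matching edges, and each of these gives an alternating $6$-cycle through $ab$. Switching along the cycle gives another perfect matching. Each perfect matching arises in at most $d$ ways, since $a'b'$ determines the switch.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

We cut each tree into pieces of bounded size and embed the cut vertices first. The heart of the proof is a fractional packing of the pieces. View the edges of $K_n$ as a triangle. Its top row is a star and its diagonal is a path, and removing either one leaves a smaller triangle. This is in the spirit of the packings of stars and paths in \cite{GL,ZL}. We let a general tree consume the top row and the diagonal simultaneously, at rates determined by its shape.

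Vertices of very large degree prevent a direct use of the nibble, so we allot their edges in advance by random matchings. (Such vertices also receive separate treatment in the proofs of Ringel's conjecture \cite{MPS,KS}.) The last edges are absorbed by leaves or by bare paths. For leaves we follow the method of orientations and random matchings of Allen, B\"ottcher, Clemens and Taraz \cite{ABCT}. For paths we use iterative absorption ending with single leaves, as in \cite{JKKO}, after correcting parities with leaves, as in \cite{ABCHPT}.

\begin{proof}
By decreasing $\eps$ we may assume that it is small and that every $T_i$ with $i\le\eps n$ has at least $\eps n$ non-leaves. Choose constants
\begin{multline*}
\eps\gg\sigma\gg\rho\gg\beta\gg\mu\gg\gamma_B\gg\xi\gg1/L_0\gg1/L\\
\gg\lambda\gg\gamma_A\gg\delta\gg\eta\gg1/M\gg1/K\gg1/n.
\end{multline*}
We call $T_i$ \emph{large} if $i\le\eps n$, \emph{top} if $i\le\delta n$, \emph{flexible} if $\sigma n<i\le(\sigma+2\sigma^2)n$, and \emph{tiny} if $|T_i|\le n/K$. At least one of the following cases holds, and we fix one that does.

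{\bf Case A:} There are $\sigma^2n$ flexible trees that have $\lambda n$ independent leaves. Put $\gamma=\gamma_A$ and $\mu_0=0$.

{\bf Case B:} There are $\sigma^2n$ flexible trees that do not. Put $\gamma=\gamma_B$ and $\mu_0=\mu$.

Call these $\sigma^2n$ trees \emph{absorbing}, and put $q=1-\gamma-2\eta$.

Pair up the non-tiny trees of order at most $8\mu n$ (one may be left over), and glue each pair at a vertex. It suffices to pack the new family. After renumbering the glued trees, the non-tiny trees are $T_1,\dots,T_{n'}$, where $n'\le n-4\mu n$ and $|T_i|\le n-i+16\mu n$. From now on $i$ ranges over $1,\dots,n'$.

\step{Partition of $K_n$}
Put $b=n^{0.1}$. Partition $V=V(K_n)$ into \emph{clusters} of size $b$ or $b+1$, and group the clusters into $M$ \emph{blocks} of size $(1+o(1))n/M$. Let $Z$ be a union of $3\mu M$ blocks. Put $U_0=V$ and $N_0=n$.

In Case~B choose also sets $Z=U_1\supset U_2\supset\dots\supset U_k$ of sizes $N_j=|U_j|$, where $N_{j+1}=\lfloor N_j/2\rfloor$ for $j\ge1$ and $n^{0.24}\le N_k\le3n^{0.24}$. Put $W_j=U_j\setminus U_{j+1}$ for $0\le j<k$, and $W_k=U_k$. Let $U^*$ be the largest $U_j$ with $N_j\le\gamma^5n$. In Case~A put $U^*=\emptyset$.

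\step{Partition of the trees}
In Case~B, first remove two \emph{parity leaves} from each $T_i$ with $n/4<i\le9n/10$, and mark their neighbors.

Apply Claim~\ref{cut} to each $T_i$ to get $H_i\subset S_i$. The vertices of $H_i$ are \emph{hubs}, and the components of $T_i-S_i$ are \emph{pieces}. The neighbors of a piece in $S_i$ are its \emph{attachments}, and their neighbors in the piece are its \emph{roots}. A vertex of a piece is \emph{odd} or \emph{even} according to its distance from the attachments. Thus each root is odd and is adjacent to exactly one attachment. For $x\in S_i$ let $d(x)$ be the number of pieces attached to $x$, and put $D_i=\sum_{x\in S_i}d(x)\ge n/(2K^2)$.

Using Claim~\ref{bare}, we set aside the following parts of the trees.
\begin{enumerate}\itemsep0em
\item[(1)] From each top tree remove $4\rho n$ \emph{spare} vertices of degree $1$ or $2$, whose closed neighborhoods are disjoint from each other and from $S_i$.
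\item[(2)] In Case~A, remove from each absorbing tree the same number of \emph{spare} leaves, again with closed neighborhoods disjoint from each other and from $S_i$. Their neighbors are called \emph{anchors}. Let $\cT_0$ be the set of absorbing trees.
\item[(3)] In Case~B, choose disjoint sets $\cT_0,\dots,\cT_{k-1}$ of absorbing trees with $|\cT_j|=N_{j+1}/\sqrt\mu$. In each tree of $\cT_j$ take $c_j$ disjoint bare paths of length $L+4$ avoiding $S_i$, and remove their edges and inner vertices. Their ends are called \emph{anchors}.
\end{enumerate}
We choose the numbers so that (1)--(3) remove
\begin{equation}\label{aside}
\left(1-q(1-\mu_0^2)\right)n^2/2+(5\pm1)\eta n^2
\end{equation}
edges in total. In Case~A this gives $(\gamma/2\pm\delta)n^2$ anchors, with at most $\gamma n/\sigma^2$ in each tree. In Case~B put $\Gamma_j=Lc_j|\cT_j|$. For $j\ge1$ choose $c_j$ so that
\begin{equation}\label{gamma}
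\Gamma_j=(1/9-\beta)(N_j^2-N_{j+1}^2)/2+O(N_j),
\end{equation}
and then choose $c_0$ to satisfy \eqref{aside}. As $N_1^2/9=(\mu^2+o(1))n^2$, we get $\Gamma_0=\beta N_1^2/2+O(\gamma)n^2$. Thus $0<\Gamma_j\le N_{j+1}^2$ for all $j$. In both cases an absorbing tree loses at most $\mu n$ edges, and Claim~\ref{bare} supplies enough leaves or paths. In Case~B we also put $f=N_k\lfloor(1/9-\beta)N_k/2\rfloor$ and call the $f$ smallest trees \emph{final}.

Let $F_i$ be what remains of $T_i$. Let $e_i$ be the number of edges of $F_i$ that are not inside $S_i$, and put $\theta_i=D_i/e_i\in(0,1]$.

Root a large tree at a vertex of $S_i$. Every odd non-leaf has a child that is even or lies in $S_i$, so there are at least $\eps n/2-|S_i|$ even vertices. Each of them is joined to its parent by an edge inside a piece. Hence
\begin{equation}\label{large}
\text{if $T_i$ is large, then $F_i$ has at least $\eps n/3$ even vertices and $\theta_i\le1-\eps/3$.}
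\end{equation}

\step{Packing of the sets $S_i$}
Give $x\in S_i$ the \emph{weight} $d(x)/D_i$. The $\eta^{-2}$ heaviest hubs of a tree (or all of them, if there are fewer) are \emph{principal}. The \emph{type} of the tree is the decreasing list of their weights, rounded up to multiples of $\eta^3$. Split the trees of each type into \emph{batches} of $b$ trees and at most one smaller batch. There are $O(1)$ types and $n'\le n-4\mu n$, so each batch can be given its own cluster outside $Z$. Let $I_i$ be the cluster of $T_i$, and let $Q_i$ be the block containing it.

\begin{claim}\label{S}
The forests $T_i[S_i]$ have a packing $\phi$ such that:
\begin{enumerate}\itemsep0em
\item[(S1)] $H_i$ is mapped into $I_i$, and $S_i\setminus H_i$ into $Q_i\setminus I_i$;
\item[(S2)] each vertex of $V$ receives total weight at most $1+2\eta$, at most $K$ marked vertices and at most $2n/\sqrt K$ edges;
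\item[(S3)] for each batch and each cluster other than its own, the sum of $d(x)$ over the vertices $x$ of the batch placed in that cluster is at most $2n^{0.99}$.
\end{enumerate}
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}
Label $b$ vertices of each cluster by $\mathbb Z_b$. The $j$th tree of a batch puts its $t$th principal hub on the vertex $j+2^t$. The nonzero differences $2^t-2^{t'}$ are distinct, so no edge is used twice. Each vertex receives at most one hub for each $t$, and so weight at most $1+\eta$.

Next embed the other hubs of all trees, and then the rest of the sets $S_i$, using a breadth-first order in each tree. These vertices have weight at most $\eta^2$. Let $W=I_i$ in the first of these two rounds and $W=Q_i$ in the second. At most $|W|$ trees have used $W$, so at least $\eta|W|/2$ vertices of $W$ carry weight at most $1+\eta$. We choose one of these that is new to the tree and has uncolored edges to the embedded neighbors, subject to the following exclusions.

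In both rounds we exclude a vertex if it carries $K$ marked vertices, or if the degrees in the forests $T_i[S_i]$ of the vertices it carries sum to more than $n/\sqrt K$. This excludes at most $22|W|/\sqrt K$ vertices. In the first round we also exclude it if the corresponding sum for the forests $T_i[H_i]$ exceeds $\sqrt b$. This excludes $o(b)$ vertices. There are at most $\eta^{-2}+1$ embedded neighbors, so colored edges rule out only $O(\sqrt b)$ more. In the second round we also exclude $I_i$, and the at most $bn^{0.01}$ clusters in which the sum in (S3) already exceeds $n^{0.99}$. Here there are at most three embedded neighbors, so colored edges rule out at most $6n/\sqrt K$ vertices. Thus a choice always exists.
\end{proof}

Let $h_i(u)$ be the weight that $T_i$ puts on $u\in V$. Then $h_i$ is a probability distribution that vanishes on $Z$. By (S2), at most $2n$ pieces are attached at any vertex of $V$.

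In Case~B, order $V$ as $v_1,\dots,v_n$ with $v_n\in U_k$. For each $j<n$ choose a new parity leaf, in a tree $T_i$ with $v_j,v_{j+1}\notin Q_i$. \emph{Protect} the pairs $(i,v_j)$ and $(i,v_{j+1})$, and the two edges from the image of the leaf's neighbor to $v_j$ and $v_{j+1}$. By (S2) every vertex lies in $O(1)$ protected edges. There are $1.3n$ parity leaves, so we can choose greedily in such a way that nothing is protected twice. The parity leaves that were not chosen will be embedded along with the tiny trees.

\step{A fractional packing of the pieces}
Put $\rho_i=\rho$ if $T_i$ is top or absorbing, and $\rho_i=0$ otherwise.

\begin{claim}\label{frac}
There is a number $p=1/9+O(\gamma)$ for which the following holds. Put $r(uv)=p$ if $u,v\in Z$ and we are in Case~B, and $r(uv)=\gamma$ otherwise. For each $i$ there is a random pair $(\nu_0,\nu_1)$ of probability distributions on $V$. They come from a fixed family of size $O(1)$, and their values are at most $3/(\eta n)$. No block meets both supports, and $Q_i$ meets neither. Given the pair, extend $\phi$ by sampling the even vertices of $F_i$ from $\nu_0$ and the odd vertices from $\nu_1$, independently. For this \emph{ideal map}:
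\begin{enumerate}\itemsep0em
\item[(F1)] the expected number of vertices of $F_i-S_i$ on any $v$ is at most $1-2\rho_i-2\eta$, and the expected number of roots is at most $1-\mu$;
\item[(F2)] counting the $e_i$ edges of all trees, the expected number on any edge $uv$ is at most $1-r(uv)-3\eta/2$, and the expected number at any vertex $u$ is at least $\sum_v(1-r(uv))-\eta^{1/3}n$;
\item[(F3)] if $T_i$ is absorbing, then each vertex of $F_i-S_i$ lands on each $v\notin Q_i$ with probability between $\eps/(8n)$ and $(1+3\sigma)/n$.
\end{enumerate}
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}
\emph{Times.} Put $g=\eta n$. For $\tau\in[0,n]$ let $\ell(\tau)$ be the largest multiple of $g$ not exceeding $\max(0,n-\tau-2g)$. We partition $[0,n]$ into sets $B_0,B_1,\dots,B_{n'}$, and write $\Lambda_i=\int_{B_i}\ell$ and $q_i=e_i/\Lambda_i$. Let $B_0=[n-\mu_0n,n]$. If $T_i$ is not flexible, choose an interval $B_i$ with $q_i=q$ inside
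\[
\begin{cases}
[(1+\mu)(i-1),\,(1+\mu)i]&\text{if } i\le\sigma n,\\
[i-20\mu n-1,\,i-20\mu n]&\text{if } i>(\sigma+2\sigma^2)n.
\end{cases}
\]
In the first range this is possible because $\ell\ge(1-3\sigma\mu)e_i$ there. In the second range $\ell\ge e_i+3\mu n$, so it is possible and $|B_i|\le1-2\mu$.

Let $B^*$ be the rest of $[0,n]$. Every non-flexible tree with $\delta n<i\le n-\sqrt\mu n$ has $|B_i|\ge1-21\sqrt\mu$, so $|B^*|\le(2\sigma^2+23\sqrt\mu)n$. On the other hand $B^*$ contains a subinterval of $[\sigma n,2\sigma n]$ of length $(2\sigma^2-22\mu)n$. Cut this subinterval, and the rest of $B^*$, into intervals on which $\ell$ is constant. Divide each of them among the flexible trees in proportion to $e_i$. A flexible tree has $e_i=(1-\sigma\pm3\sigma^2)n$. Therefore $|B_i|\le1+8\sigma^2$, and all but a $\sigma$-fraction of $B_i$ lies in $[\sigma n,2\sigma n]$.

By \eqref{aside} we have $0\le q\int_0^{n-\mu_0n}\ell-\sum_ie_i\le7\eta n^2$. The flexible trees all have the same $q_i$, so $q-\sqrt\eta\le q_i\le q$ for every $i$. By \eqref{large}, we have $\theta_i|B_i|\le1-2\mu$ for every tree and $\theta_i|B_i|\le1-\eps/4$ for large trees.

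\emph{Positions.} Define a continuous function $a(\tau)$ by $a(0)=0$, $a'=0$ on $B_0$, and
\[
a'=(1-\theta_i)(1-\kappa)\ \text{ on }B_i,\qquad\text{where }\kappa(\tau)=\frac{a(\tau)}{2n}\le\frac12 .
\]
Put $y(\tau)=n-\tau+a(\tau)$. At time $\tau$ we think of $a$ as the width of the diagonal band already consumed, and of $y$ as the height of the top row. On $B_i$ we have $-y'=\theta_i+(1-\theta_i)\kappa$. So $-y'\ge\kappa$ everywhere, and $y$ decreases strictly from $n$ to $a(n)$. All times up to $\eps n/2$ belong to large trees, so
\begin{equation}\label{a}
a(\tau)\ge\eps\tau/6\qquad\text{for }\tau\le\eps n/2.
\end{equation}

We assign a distribution $\pi_s$ on $V$ to each position $s\in[0,n]$. Let $\nu_Z$ be uniform on $Z$, and let $\nu^*$ be a distribution to be specified. Put $\pi_s=\nu_Z$ for $s\le\mu n$ and $\pi_s=\nu^*$ for $\mu n<s\le a(n)$. Let $\bar\pi_\tau$ be the average of $\pi_s$ over $[0,a(\tau)]$. For $\tau\in B_i$ let $\pi_{y(\tau)}$ be the mixture of $h_i$ and $\bar\pi_\tau$ in the ratio $\theta_i:(1-\theta_i)\kappa(\tau)$. For $\tau\in B_0$ let $\pi_{y(\tau)}=\nu_Z$.

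Then $\int_0^n\pi_s\,ds$ is $\sum_i\theta_i|B_i|h_i$ plus multiples of $\nu_Z$ and $\nu^*$. The first summand is at most $1$ by (S2), and it vanishes on $Z$. The coefficient of $\nu_Z$ is at most $\mu n+\mu_0n+\mu n/2<|Z|$. The coefficient of $\nu^*$ is at least $a(n)-\mu n\ge\eps^2n/13$. So we can choose $\nu^*$, with values at most $13/(\eps^2n)$, such that
\begin{equation}\label{one}
\int_0^n\pi_s(v)\,ds=1\qquad\text{for every }v\in V.
\end{equation}

\emph{The distributions.} We first ignore the blocks. Choose $\tau\in B_i$ with density $\ell/\Lambda_i$. Choose uniformly one of the intervals $[jg,(j+1)g)\subset[0,\ell(\tau))$, and let $\nu_1$ be the average of $\pi_s$ over it. With probability $1-\kappa(\tau)$, shift this interval up by $(\lfloor a(\tau)/g\rfloor+1)g$ and let $\nu_0$ be the average over the shifted interval, which lies in $(a(\tau),y(\tau))$. Otherwise let $\nu_0$ be $\nu_Z$ or $\nu^*$, chosen so that its mean is $\bar\pi_\tau$. All of these distributions have values at most $1/g$.

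\emph{Vertices.} By \eqref{one}, an odd vertex lands on $v$ with probability at most $|B_i|/\Lambda_i$. So the expected number of roots on $v$ is at most $\theta_i|B_i|\le1-2\mu$. Next,
\[
\ell(\tau)\kappa(\tau)\bar\pi_\tau(v)\le(1-\kappa(\tau))\int_0^{a(\tau)}\pi_s(v)\,ds,
\]
and the shifted intervals avoid $[0,a(\tau)]$. So an even vertex lands on $v$ with probability at most $(1-\kappa_i)|B_i|/\Lambda_i$, where $\kappa_i$ is the average of $\kappa$ over $B_i$. This saving is the source of slack for the large trees. By \eqref{large} and \eqref{a}, the expected number of vertices of $F_i-S_i$ on $v$ is at most
\[
\begin{array}{ll}
(1-4\rho)/(1-2\delta)\le1-3\rho&\text{if $T_i$ is top},\\[4pt]
\dfrac{n-i+1-\eps^2(i-1)/36}{n-(1+\mu)i-3g}\le1-\delta^2&\text{if }\delta n<i\le\sigma n,\\[10pt]
(1+4\sigma^2-\eps^2\sigma/39)(1+8\sigma^2)\le1-3\rho&\text{if $T_i$ is flexible},\\[4pt]
|B_i|\le1-2\mu&\text{otherwise.}
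\end{array}
\]

If $T_i$ is absorbing, then $1/n\le|B_i|/\Lambda_i\le(1+2\sigma)/n$. For $\tau\le2\sigma n$, both the unshifted and the shifted intervals cover $[3\sigma n,n-3\sigma n]$. Since $-y'\ge\kappa$, \eqref{a} gives $y(\eps n/2)\le n-\eps^3n/96<n-3\sigma n$. Thus the positions outside $[3\sigma n,n-3\sigma n]$ involve only the $h_j$ of large trees, $\nu_Z$ with coefficient at most $3\mu n/2$, and $\nu^*$ with coefficient at most $6\sigma n$. They contribute at most $1-\eps/6$ to \eqref{one}. So each vertex of $F_i-S_i$ lands on $v$ with probability at least $\eps/(7n)$.

\emph{Edges.} For a function $\chi$ on the triangle $0\le s<s'\le n$, write
\[
\chi[uv]=\iint\chi(s,s')\big(\pi_s(u)\pi_{s'}(v)+\pi_s(v)\pi_{s'}(u)\big)\,ds\,ds'.
\]
By \eqref{one}, the constant function $1$ gives the value $1$. We cover the triangle as follows. At time $\tau$ we cover the segment $[0,\ell(\tau))\times\{y(\tau)\}$. We also cover, at rate $a'(\tau)/g$, each square that is the product of an interval $[jg,(j+1)g)\subset[0,\ell(\tau))$ and its shift. Let $\chi_i$ be the multiplicity with which points are covered during $B_i$.

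The expected number of the $e_i$ edges of $F_i$ on $uv$ is exactly $q_i\chi_i[uv]$. Indeed, the $\theta_ie_i$ edges between attachments and roots give the $h_i$ part of the segments. The $(1-\theta_i)e_i$ edges inside pieces give the $\bar\pi_\tau$ part of the segments, and the squares.

Put $\chi=\sum_{i\ge0}\chi_i$. We claim that $\chi\le1$. A square is covered only while $\lfloor a/g\rfloor$ has one particular value, so its multiplicity is at most $1$. On the squares of time $\tau$ we have $s'<y(\tau)$ and $s'-s<a(\tau)+2g$. On the segment of time $\tau'$ we have $s'=y(\tau')$ and $s'-s>a(\tau')+2g$. Since $y$ decreases and $a$ does not, squares never meet segments. This proves the claim.

In Case~B the segments of $B_0$ have area $\mu^2n^2/2-O(\eta)n^2$, and $\pi_s=\pi_{s'}=\nu_Z$ on them. So $\chi_0[uv]$ equals a constant $1/9+O(\gamma)$ for $u,v\in Z$, and is $0$ otherwise. We define $p$ so that, in both cases, $q(1-\chi_0[uv])=1-r(uv)-2\eta$. This number bounds the expected number of edges on $uv$.

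Next we show that $\chi$ nearly fills each line of the triangle. The line $s=s_0$ is covered at rate $a'-y'=1$ as long as $\ell>s_0$, so it lacks at most $3g$. The line $s'=s_0$ is covered by squares at rate $a'$ until the first time $\tau_0$ at which $a\ge s_0-g$ or $y\le s_0+3g$. In the first case it lacks at most $g$. In the second case let $\tau_1$ be the time with $y(\tau_1)=s_0$, or $\tau_1=n$ if there is none. From $-y'\ge aa'/(2n)$ we get $a(\tau_1)^2-a(\tau_0)^2\le12gn$, and so $a(\tau_1)-a(\tau_0)\le4\sqrt\eta n$. Either the segment of time $\tau_1$ covers a length of at least $s_0-a(\tau_1)-3g$ on this line, or $a(\tau_1)=y(n)\ge s_0$. So the line lacks at most $5\sqrt\eta n$. By \eqref{one} we get $\sum_v(1-\chi[uv])\le6\sqrt\eta n$. Hence the expected number of edges at $u$ is at least $\sum_v(1-r(uv))-O(\sqrt\eta)n$.

\emph{Blocks.} Given $(\nu_0,\nu_1)$, label each block other than $Q_i$ with $0$ or $1$ uniformly at random. Condition on the event that, for $c=0,1$, the blocks labeled $c$ have $\nu_c$-measure $(1\pm\eta^2)/2$. Each block has measure at most $2/(\eta M)$, so by Chebyshev's inequality this event has probability at least $1-\eta^2$. Replace $\nu_c$ by its normalized restriction to the blocks labeled $c$.

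Now no vertex of a piece lands in $Q_i$, and none of the $e_i$ edges lands inside a block. These outcomes previously accounted for at most $\eta n$ of the expected edges at any vertex, as $1/M\ll\eta$. The probability of every other position of a vertex or an edge changes by a factor $1+O(\eta^2)$. So (F1)--(F3) hold.
\end{proof}

\step{Reserving edges and vertices}
For $x\in H_i$ and $v\notin Q_i$ put
\[
t(x,v)=d(x)\left(\mathbb E\nu_1(v)+\eta/(10n)\right),
\]
where $\nu_1$ belongs to $T_i$. View $(x,v)$ as a link between the edge $\phi(x)v$ and the pair $(i,v)$. The links form a bipartite multigraph. By (F1) and (F2), the numbers $t(x,v)/((1-\gamma)(1-\eta))$ form a fractional matching in it. Recall that a fractional matching of a bipartite multigraph is a convex combination of matchings.

For each pair of distinct clusters $I,J$ that lie in different blocks or both in $Z$, we make the following independent \emph{experiment}. With probability $r(uv)$, where $u\in I$ and $v\in J$, put all edges between $I$ and $J$ into the \emph{reserve} graph $R$. Otherwise choose a random matching, with the above marginals, among the links whose edges join $I$ to $J$. Then delete each of its links independently with probability $\eta$. The surviving links are \emph{ties}. Since $Z$ carries no hubs, $(x,v)$ is a tie with probability exactly $t(x,v)$. An edge between $I$ and $J$ is \emph{open} if it is neither in $R$ nor in a tie.

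To finish the experiment, consider the pairs $(i,v)$ that are in no tie, where one of $I,J$ is $I_i$ and $v$ lies in the other. For each of them independently, we put $v$ into a set $Y_i$, or put $v$ into a set $Y_i'$, or declare $(i,v)$ \emph{open}. We do this so that each of the first two outcomes has unconditional probability $\rho_i$.

Call an edge meeting a piece \emph{ordinary} if it contains no hub. Call a vertex of a piece \emph{ordinary} if it is not adjacent to a hub. By (F1) and (F2):
\begin{equation}\label{open}
\parbox{0.85\textwidth}{the probability that an edge between blocks is open exceeds by at least $\eta$ the expected number of ordinary edges on it under the ideal maps; the same holds for a pair $(i,v)$ with $v\notin Q_i$ and the ordinary vertices of $F_i$ on $v$.}
\end{equation}

With high probability the following hold, for every $j$ for which $\cT_j$ is defined.
\begin{enumerate}\itemsep0em
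\item[(R1)] Every vertex $u$ has degree $\sum_vr(uv)\pm\eta n$ in $R$.
\item[(R2)] If $T_i$ is top or absorbing, then every vertex has at least $\gamma\rho n/2$ $R$-neighbors in $Y_i\setminus Z$, and any two vertices have at least $\gamma^2\rho n/2$ common ones.
\item[(R3)] Let $s\ge\delta n$. Given $s$ disjoint sets of size $1$ or $2$ and $s$ further vertices, at least $\gamma^2s^2/2$ of the pairs (set, vertex) are completely joined in $R$.
\item[(R4)] Given at least $\delta N_j$ trees of $\cT_j$ and at least $\delta N_j$ vertices of $U_j$, at least a $\rho/2$-fraction of the pairs $(T_i,v)$ have $v\in Y_i$.
\item[(R5)] In Case~A, $e(R[X])\le\gamma|X|^2/2+\eta n|X|$ for all $X\subset V$, and vertices in different clusters have at most $2\gamma^2n$ common $R$-neighbors.
\item[(R6)] In Case~B, let $T_i\in\cT_j$. Every vertex has at least $\gamma\rho N_{j+1}/3$ $R$-neighbors in $Y_i'\cap W_{j+1}$, and any two vertices of $Z$ have at least $\rho N_{j+1}/200$ common ones. In $R[U_{j+1}]$ all degrees are $(p\pm\eta)N_{j+1}$ and all codegrees are at least $N_{j+1}/90$.
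\item[(R7)] In Case~B, any set of at most five vertices of $U_j$ in distinct clusters lies in $Y_i$ for at least $\rho^5|\cT_j|/2$ trees of $\cT_j$. Any two vertices lie in $Y_i$ for at least $\gamma\rho^2|\cT_0|/2$ trees of $\cT_0$.
\end{enumerate}
To compute the expectations, note that pairs within a block outside $Z$ are negligible and that different experiments are independent. When events come from the same experiment, we use that a reserved pair of clusters has no ties. Given that it is reserved, the events $v\in Y_i$ for its different vertices $v$ are independent and have probability at least $\rho$, and likewise for $Y_i'$. For concentration, apply \eqref{mcd} with $A=O(N_j)$ and $B=O(b)$, where $j=0$ in (R1)--(R3) and (R5). For (R3), (R4) and the first part of (R5) we instead have $A=O(N_j^2)$ and $B=O(b^2)$. This suffices for a union bound over $n^{O(N_j)}$ choices, as $N_j\ge n^{0.24}$.

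\step{Packing of the pieces}
For an edge $uv$ between blocks, let $E(uv)$ be the indicator that it is open, divided by the probability of this event. For an ordinary vertex $z$ of $F_i$, let $X_z(v)$ be the indicator that $(i,v)$ is open, normalized in the same way. For a root $z$ adjacent to a hub $x$, let $X_z(v)$ be the normalized indicator that $(x,v)$ is a tie. We call all of these \emph{factors}. The first two kinds are at most $1/\eta$. The third kind is $O(n^{0.02})$, because $d(x)\ge n^{0.98}$.

A \emph{placement} of a piece of $T_i$ is a map $\psi$ from its vertices in $F_i$ to distinct clusters' vertices, which has positive probability under the ideal map and uses no protected edge or pair. Let $w(\psi)$ be this probability multiplied by the factors $X_z(\psi(z))$ of all its vertices and the factors $E$ of the images of all its ordinary edges. We regard $\psi$ as a hyperedge consisting of the piece, the pairs $(i,\psi(z))$ and the images of its ordinary edges. A matching of placements of positive weight extends $\phi$ to a packing that avoids $R$, and in which $T_i$ avoids $Y_i\cup Y_i'$. The edges at hubs cause no conflict, because each edge is in at most one tie.

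\begin{claim}\label{round}
With high probability there is such a matching with the following properties, where (N3)--(N5) count only within the pieces that it places.
\begin{enumerate}\itemsep0em
\item[(N1)] The unplaced pieces of each tree have at most $n/K$ vertices, which include more than $b$ spare vertices if the tree is top. At most $n/K$ unplaced pieces are attached at any vertex of $V$.
\item[(N2)] At least $\sum_v(1-r(uv))-2\eta^{1/3}n$ edges are used at each vertex $u$.
\item[(N3)] Let $v\notin I_i$. The number of spare vertices of $T_i$ whose neighbors all lie on $R$-neighbors of $v$ is at least $\gamma^2\rho n$ if $T_i$ is top. It is at most $2\gamma^2n/\sigma^2$ if $T_i$ is absorbing.
\item[(N4)] Each vertex carries between an $\eps/(10n)$-fraction and a $(1+4\sigma)/n$-fraction of all anchors.
\item[(N5)] In Case~A, let $u\ne v$. The number of anchors on $u$ from trees with $v\in Y_i$ is at least $\eta^2n$. It is at least $\rho\eps\gamma n/30$ if $u$ and $v$ lie in different clusters.
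\end{enumerate}
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}
Let $z$ be a vertex of $F_i-S_i$ and let $\nu$ be a possible distribution for it. Let $U$ be a set of at most $K$ vertices in distinct clusters other than $I_i$, whose blocks do not meet the support of $\nu$. With high probability, for all such choices,
\[
\sum_v\nu(v)X_z(v)\prod_{u\in U}E(uv)=1+o(1).
\]
Indeed, the factors in each term are independent with mean $1$, and \eqref{mcd} applies with $A=O(n^{0.02})$ and $B=O(n^{-0.88})$. Omitting $O(b)$ values of $v$ does not affect the estimate.

Now prescribe the images of some vertices of a piece. Condition on $(\nu_0,\nu_1)$ and sum over the other vertices one at a time, using the last display. We obtain:
\begin{equation}\label{pin}
\parbox{0.85\textwidth}{the total weight of the placements with the prescribed images is $1+o(1)$ times the ideal probability of these images, times those factors that involve only prescribed vertices and attachments.}
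\end{equation}
The only exception is that the weight is $0$ if the prescribed images repeat a cluster or use something protected.

\emph{Degrees.} By \eqref{pin}, each piece has weighted degree $1+o(1)$. A pair $(i,v)$ in a tie $(x,v)$ has degree at most $(1+o(1))d(x)\mathbb E\nu_1(v)/t(x,v)\le1+o(1)$.

The degree of an open pair or open edge is at most $1+o(1)$ times its own factor times a sum $\Sigma$. Here $\mathbb E\Sigma$ is the expected number in \eqref{open}. So it suffices to show that $\Sigma=\mathbb E\Sigma+o(1)$. For a pair $(i,v)$, the only random factors in $\Sigma$ are $E(\phi(x)v)$ with $x\in S_i\setminus H_i$. By (S3) we may take $A=O(1)$ and $B=O(n^{-0.01})$ in \eqref{mcd}. For an edge, the terms coming from edges between attachments and roots satisfy the same bounds, again by (S3). The other terms come from $O(n^2)$ edges inside pieces, and each is $O(n^{-1.98})$. An experiment affects only the $O(bn)$ pieces that belong to the batch of one of its clusters or are attached in one of its clusters. So here $A=O(n^{0.02})$ and $B=O(n^{-0.88})$. Thus with high probability all degrees are at most $1+o(1)$.

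\emph{Codegrees.} By \eqref{pin}, prescribing $j$ vertices of a given piece leaves weight $O(n^{-0.98j})$. Requiring two given elements of the hypergraph does one of the following. It prescribes one vertex of one piece, or two vertices of one of $O(n)$ pieces, or at least three vertices of one of $O(n^2)$ pieces. Or else the elements are $(i,v)$ and $\phi(x)v$ with $x\in S_i\setminus H_i$, and it prescribes an ordinary root of one of $d(x)\le n^{0.99}$ pieces, each of which contributes $O(1/n)$. So all codegrees are $O(n^{-0.01})$.

\emph{Counts.} We apply Corollary~\ref{nibble} to the weights $(1-K^{-2})w$. Counting the vertices, the spare vertices and the attachments of the placed pieces gives (N1).

By \eqref{pin}, the weighted total of each count in (N2)--(N5) is asymptotic to a sum of terms with at most two prescribed vertices. In a term affected by a given experiment, a vertex that is summed over lies in one of two given clusters, or (in the counts at a fixed vertex $u$) the piece is one of $O(bn)$ given pieces. So \eqref{mcd} applies with $A=O(n^{1.04})$ and $B=O(n^{0.14})$, and each sum is within $o(n)$ of its mean. The exceptions to \eqref{pin} change the means by $o(n)$.

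The means for (N2) and (N4) are given by (F2) and (F3). For (N3), ignore the $O(n^{0.99})$ pieces of $T_i$ attached in the cluster of $v$. Each required edge from $v$ to another block then lies in $R$ independently of the other required edges and of the factors. Its probability is at least $\gamma$, with equality in Case~A. The block of $v$ has negligible ideal probability. For (N5), ignore the trees with $u$ or $v$ in $Q_i$, and use (F3). If $u$ and $v$ lie in different clusters, then the event $v\in Y_i$ is independent of the factors at $u$. Otherwise, given that these factors are nonzero, the random deletion leaves $(i,v)$ in no tie with probability at least $\eta$. So $v\in Y_i$ with conditional probability at least $\eta\rho$. Every count that is not identically zero has mean of order $n$, and the claim follows.
\end{proof}

Fix an outcome satisfying (R1)--(R7) and a matching as in Claim~\ref{round}. For each top tree, put spare vertices of its unplaced pieces on all vertices of $I_i$ that it does not yet use. Then embed the rest of each $F_i$, and any parity leaves that were not chosen, greedily inside $Q_i$. Embed the tiny trees, except for the final ones, greedily inside one block outside $Z$.

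Here we use breadth-first order, so each new vertex has at most three embedded neighbors. We avoid the vertices of $V$ that have received, in this step, tree vertices of total degree more than $n/\sqrt K$. By (N1) and (S2) these form a negligible part of each block, and each vertex lies in at most $5n/\sqrt K$ colored edges inside its block. So the greedy embedding succeeds. It adds at most $2n/\sqrt K$ anchors to any vertex.

All of $R$ is still uncolored. By (N2) and (R1), each vertex lies in at most $\delta n$ other uncolored edges.

\step{Packing of the top trees}
We finish the top trees one at a time. We use only uncolored edges of $R$ that are not protected and not inside $U^*$. Each top tree uses at most two of these edges at any vertex, so at most $2\gamma^5n$ edges of $R$ are ever unavailable at a vertex.

Join a remaining spare vertex of $T_i$ to a vertex $v$ not used by $T_i$ if all edges from $v$ to the images of its neighbors are available. The unused vertices include $Y_i$ and avoid $I_i$, and there are at least as many of them as remaining spare vertices. Put $s=\gamma^2\rho n/4$. By (R2) and (N3), this bipartite graph has minimum degree at least $s$. By (R3), any $s$ vertices on each side span at least $\gamma^2s^2/2-2\gamma^5ns>0$ edges. So Claim~\ref{match} completes $T_i$.

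Each vertex now lies in at most $2\delta n$ colored edges of $R$. From here on $G$ denotes the current graph of uncolored edges. Note that $e(G)$ always equals the number of tree edges still to be embedded.

\step{Completion in Case A}
Only the spare leaves of the absorbing trees remain. First we use them to cover the edges of $G$ inside clusters. For such an edge $uv$, choose an unused anchor on $u$ whose tree has $v\in Y_i$, does not yet use $v$, and has been chosen fewer than $\sqrt n$ times. Put its leaf on $v$. There are at most $nb$ such edges, so only $o(n)$ of the $\eta^2n$ anchors in (N5) are ever excluded.

Let $d^+(u)$ be the number of anchors on $u$ that still need a leaf. These numbers sum to $e(G)$, and by (N4),
\[
\eps\gamma n/25\le d^+(u)\le(1+5\sigma)\gamma n/2.
\]
We orient $G$ with these outdegrees. First select each edge with probability $\sigma$, and orient the selected edges at random. By (R2) we may assume that each vertex lies in at most $2\sigma\gamma n$ selected edges and has at least $\sigma\rho\gamma n/5$ outneighbors in $Y_i$ for each absorbing $T_i$. Now apply Theorem~\ref{hakimi} to the other edges and the remaining outdegrees. By (R5), $e(G[X])\le\gamma|X|^2/2+\delta n|X|$ for all $X$. This gives the required inequality when $|X|\le\eps n/50$. For larger $X$, the number of unselected edges meeting $X'=V\setminus X$ is at least
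\[
|X'|(1-4\sigma)\gamma n-\gamma|X'|^2/2\ge|X'|(1/2+\eps/100-4\sigma)\gamma n\ge\sum_{u\in X'}d^+(u),
\]
which again gives the required inequality.

For each $u$, form a bipartite graph $G_u$ between the $d=d^+(u)$ remaining anchors on $u$ and the $d$ outneighbors of $u$. Join the anchor of $T_i$ to $v$ if $v\in Y_i$. Put $\alpha=\sigma\rho/10$. By the choice of the orientation and (N5), $G_u$ has minimum degree at least $2\alpha d$. By (R4), any $\alpha d$ vertices on each side span at least $\rho\alpha^2d^2/2$ edges.

We process the vertices $u$ in turn. Delete from $G_u$ the pairs $(T_i,v)$ for which $T_i$ already uses $v$, and embed the leaves according to a uniformly random perfect matching of what is left. We stop if some vertex of some unprocessed $G_u$ has lost more than $\gamma^{3/2}n$ edges. Until then Claim~\ref{match} applies with $s=\alpha d$ and $e=\alpha^3d^2$. So the matching exists, and it contains any given pair with probability at most $C/(\gamma n)$, where $C=50/(\alpha^3\eps)$.

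The anchor of $T_i$ in $G_u$ loses an edge when a leaf of $T_i$ lands on an outneighbor of $u$. The tree has at most $\gamma n/\sigma^2$ anchors. By (R5), all but $b+1$ of them lie on vertices having at most $3\gamma^2n$ common neighbors with $u$. An outneighbor $v$ loses an edge when one of the $d\le\gamma n$ trees of $G_u$ puts a leaf on $v$. By (N1) and (N3), each tree with $v\in Y_i$ has at most $3\gamma^2n/\sigma^2$ anchors on neighbors of $v$.

In both cases the loss starts at $o(n)$ and grows by at most $1$ in each step. Its conditional expected increments sum to at most $4C\gamma^2n/\sigma^2<\gamma^{3/2}n/3$. By Chernoff's bound, with high probability we never stop. This completes the packing in Case~A.

\step{Completion in Case B}
We begin with three preparations. None of them uses an edge inside $Z$, and the first two avoid the protected edges.

Remove a leaf from each final tree and put its neighbor on $U_k$, so that each vertex of $U_k$ gets $f/N_k$ of these neighbors. Embed the rest of each final tree, apart from the removed leaf, greedily outside $Z$. This is possible by (R2), since the final trees have $o(n)$ edges in total.

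Next, for each anchor of each $T_i\in\cT_j$, embed the next two vertices of its path. Put the second on a vertex of $Y_i'\cap W_{j+1}$, using no vertex more than $N_{j+1}/\sqrt L$ times. Put the first on a common neighbor in $Y_i\setminus Z$, using no vertex more than $n/\sqrt L$ times. The trees of $\cT_j$ have at most $2N_{j+1}^2/L$ anchors, and by (N4) each vertex carries at most $n/L$ anchors. So this can be done greedily by (R6) and (R2). Each tree of $\cT_j$ now lacks $c_j$ paths of length $L$ with prescribed ends in $W_{j+1}$.

Finally, define the \emph{parity} of a vertex $v$ as that of its degree in $G$, plus the number of these prescribed ends on $v$, plus the number of unembedded parity leaves whose neighbor is on $v$. Embedding a parity leaf changes the parity only of the vertex on which it lands. For $j=1,\dots,n-1$ put the $j$th chosen parity leaf on $v_j$ or $v_{j+1}$, so as to make $v_j$ even. Now every vertex outside $U_k$ is even, and embedding a path does not change this.

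At this point each vertex lies in at most $\xi N_j$ colored edges of $R[U_j]$, for every $j\ge0$. For $j\ge1$ this is because only the top trees have used such edges, and they avoided the edges inside $U^*$.

We now perform rounds $j=0,\dots,k-1$. Round $j$ completes the trees of $\cT_j$, and uses no edge of $R[U_{j+2}]$ (where $U_{k+1}=\emptyset$). After it,
\begin{equation}\label{inv}
\parbox{0.85\textwidth}{$G\subset R[U_{j+1}]$, and each vertex lies in at most $3\sqrt\beta N_{j+1}$ colored edges of $R[U_{j+1}]$.}
\end{equation}
Fix $j$ and write $N=N_j$, $N'=N_{j+1}\ge\mu N$, $\cT=\cT_j$ and $\Gamma=\Gamma_j$. Let $G'$ consist of the edges of $G$ that are not in $R[U_{j+1}]$. It lies in $U_j$ and has maximum degree at most $3N'$, and its degrees in $W_j$ are even. We have $e(G)=\Gamma_j+\dots+\Gamma_{k-1}+f$. So \eqref{gamma} and (R6) give
\begin{equation}\label{surplus}
\beta N'^2/3\le\Gamma-e(G')\le\beta N'^2.
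\end{equation}
We will decompose $G'$ into paths with both ends in $U_{j+1}$, called \emph{segments}, and assign them to the trees of $\cT$. A tree is considered to use the vertices of the segments assigned to it. For any $v\in U_j$, at most $4N'$ trees of $\cT$ with $v\in Y_i$ will ever use $v$.

\emph{Links to the next set.} By (R6), and \eqref{inv} for the previous round if $j\ge1$, each vertex of $W_j$ has at least $\gamma\rho N'/4$ uncolored edges of $R$ to $Y_i'\cap W_{j+1}$, for each $T_i\in\cT$. Select each uncolored edge of $R$ between $W_j$ and $W_{j+1}$ with probability $\xi^{1/4}$. We get a graph $G''\subset G'$ of maximum degree at most $2\xi^{1/4}N$, in which each vertex of $W_j$ has at least $\xi^{1/3}N$ neighbors in each of these sets $Y_i'$. We put $G''$ aside.

\emph{Edges inside clusters.} These occur only when $j=0$. Make each of them a segment. Assign it to a tree for which both ends are unused vertices of $Y_i$, giving no tree more than $\sqrt n$ such edges. This can be done greedily by the second part of (R7).

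\emph{Long segments.} Call a tree \emph{full} if its long segments have total length at least $(\Gamma-\beta N'^2/4)/|\cT|$. Call a vertex \emph{busy} if it is an end of at least $\xi N$ long segments. As long as possible, choose a tree $T_i$ that is not full and a path of length $L_0$ in the remaining part of $G'-G''$, whose vertices are unused vertices of $Y_i$ and are not busy. Assign this path to $T_i$ as a \emph{long} segment.

When this stops, at most $\xi N$ vertices are busy. By \eqref{surplus} and $\Gamma\le N'^2$, the set $\cT'$ of trees that are not full has size at least $\beta|\cT|/12$. Applying (R4) twice, all but $2\delta N^2$ pairs of vertices of $U_j$ lie in $Y_i$ for at least $\rho^2|\cT'|/4$ trees of $\cT'$. At most $8N'\le\rho^2|\cT'|/20$ of these trees use a vertex of the pair. For each $T_i\in\cT'$, the unused vertices of $Y_i$ that are not busy span at most $L_0N$ remaining edges, as they span no path of length $L_0$. So the number of remaining edges is at most
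\[
(2\delta+\xi)N^2+5L_0N/\rho^2\le2\xi N^2.
\]

\emph{Short segments.} Call a vertex \emph{heavy} if it lies in more than $\sqrt\xi N$ remaining edges. There are at most $4\sqrt\xi N$ heavy vertices. At each of them, pair up all but at most $b+1$ of its edges to non-heavy vertices, forming paths of length $2$ with ends in different clusters. These paths, and the remaining single edges, are \emph{short} segments. Each vertex is now an end of at most $6\sqrt\xi N$ segments of all kinds.

Extend every segment by a new edge of $G''$ at each end that lies in $W_j$. If the segment is assigned to $T_i$, extend it to an unused vertex of $Y_i'$. This is possible because $T_i$ uses at most $\xi N$ vertices of $Y_i'$ during this step. If the segment is short, extend it to a cluster that it does not yet meet.

Each vertex of $W_j$ is now left with an even number of edges of $G''$, and this number is at least $\xi^{1/3}N/2$. Pair them up into further short segments of length $2$ with ends in different clusters. This completes the decomposition of $G'$. Each vertex is an end of at most $3\xi^{1/4}N$ segments, and each short segment has at most five vertices, all in distinct clusters.

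Assign each short segment to a tree for which all of its vertices are unused vertices of $Y_i$, giving no tree more than $\xi^{1/5}N$ short segments. By (R7) there are at least $\rho^5N'/(2\sqrt\mu)$ candidates. At most $20N'$ of them use one of the vertices, and at most $3\xi^{1/20}N\le N'$ have reached the limit. So this can be done greedily.

\emph{Joining the segments.} Give each segment a \emph{cost} equal to its length plus $2$. The segments of one tree have total cost at most
\[
\left(1+\frac4{L_0}\right)\left(\frac{\Gamma-\beta N'^2/4}{|\cT|}+L_0\right)+7\xi^{1/5}N\le\left(1-\frac\beta5\right)Lc_j.
\]
Each cost is at most $L_0+4$. So we can distribute the segments among the $c_j$ missing paths of the tree, with total cost at most $L-2$ on each path. Lay them out along these paths, leaving gaps of length at least $2$ between consecutive segments and at both ends.

We fill the gaps greedily with unused vertices of $Y_i'\cap W_{j+1}$ and uncolored edges of $R[U_{j+1}]$. The gaps have $\Gamma-e(G')\le\beta N'^2$ edges in total. We avoid the vertices that have already been chosen $\sqrt\beta N'$ times, of which there are at most $\sqrt\beta N'$. Then each vertex always lies in at most $3\sqrt\beta N'$ colored edges of $R[U_{j+1}]$. A new vertex has at most two embedded neighbors, both in $U_{j+1}$, and its tree uses at most $2\sqrt\mu N'$ vertices of $Y_i'$. So a choice always exists by (R6). This completes the trees of $\cT$ and establishes \eqref{inv}.

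\emph{The final leaves.} After the last round, $G$ is a graph on $U_k$ with $f$ edges. By (R6) and \eqref{inv}, its degrees are $(1/9\pm4\sqrt\beta)N_k$ and its codegrees are at least $N_k/100$. Let $X\subset U_k$ and $X'=U_k\setminus X$. Counting paths of length $2$ from $X$ to $X'$ shows that at least $|X||X'|/100$ edges join the two sets. Since $f/N_k$ is half of the average degree,
\[
e(G[X])-|X|f/N_k\le4\sqrt\beta N_k\min(|X|,|X'|)-|X||X'|/200\le0.
\]
By Theorem~\ref{hakimi}, $G$ has an orientation in which every outdegree is $f/N_k$. Each vertex $u\in U_k$ carries $f/N_k$ final trees that lack a leaf at $u$ and have no other vertex in $U_k$. Giving each of them one edge out of $u$ completes the packing.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{approx}]
Add a path of each order from $\lfloor(1-\eps)n\rfloor+1$ to $n$, and apply Theorem~\ref{main}.
\end{proof}

\end{document}
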